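\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\Ql{\overline{\mathbb{Q}}_\ell}
\def\M{\mathcal{M}}
\def\E{\mathcal{E}}
\def\O{\mathcal{O}}
\def\Bun{\mathrm{Bun}}
\def\CT{\mathrm{CT}}
\def\std{\mathrm{std}}
\def\Hom{\mathrm{Hom}}
\def\End{\mathrm{End}}
\def\ep{\varepsilon}
\def\ab{|\cdot|}

\begin{document}

\title[Supercuspidal cohomology of non-basic Rapoport-Zink spaces]{On supercuspidal representations in the cohomology of non-basic Rapoport-Zink spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which supercuspidal representations of an unramified unitary group occur in the cohomology of some non-basic Rapoport-Zink space of a given signature. We then prove a converse to the theorem of Boyer, Mantovan and Shen: if the Newton polygon has three slopes, or if its slope $1/2$ part is large, then supercuspidal representations are absent in every degree only when the Hodge-Newton condition holds. The proof rests on the first non-zero geometric constant term of a supercuspidal representation. As applications, supercuspidal representations occur in non-basic Siegel Rapoport-Zink spaces in every genus $g\geq4$, and in the non-basic locus of proper unitary Shimura varieties of signature $(a,n-a)$ with $2\leq a\leq n/2$ and $n\geq5$.
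\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The question behind this article is whether supercuspidal representations can appear outside the basic locus of a Shimura variety. For the varieties of Harris-Taylor they cannot, because Boyer's trick shows that the non-basic strata are parabolically induced (\cite{Bo}, \cite{HT}). Mantovan \cite{Ma} and Shen \cite{Sh} extended the trick to Rapoport-Zink spaces satisfying the following condition.

\medskip
\noindent(HN): \textit{some break point of the Newton polygon lies on the Hodge polygon.}
\medskip

Shen's theorem includes the unitary groups at an inert prime, and it covers every non-basic polygon in signature $(1,n-1)$. It has since been extended to general local shtuka spaces (\cite{Han}, \cite{GI}, \cite{HI}, \cite{Wu}), always under (HN).

Two facts suggest that (HN) might be only a limitation of the method. The conjecture of Harris and Viehmann (\cite{Har}, \cite{RV}) predicts, with no such condition, that a certain alternating sum of Ext groups of the cohomology is induced. And for $GL_n$, the work of Fargues-Scholze \cite{FS} excludes supercuspidal representations from every cohomology group of every non-basic space. We show that for unitary groups the condition is nevertheless needed.

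Let $p$ be odd, $\ell\neq p$, let $F|\Q_p$ be the unramified quadratic extension, and let $G$ be the quasi-split unitary group in $n$ variables. Let $\mu$ have signature $(a,n-a)$, with $1\leq a\leq n/2$. For $b\in B(G,\mu)$ let $\M(b)$ be the local Shimura tower over $\C_p$. We say that an irreducible supercuspidal representation $\pi$ of $G(\Q_p)$ \emph{occurs in} $\M(b)$ if
\[H^i_c(\M(b),\Ql)\otimes_{G(\Q_p)}\pi\neq0\quad\text{for some }i.\]
The cohomology of the PEL Rapoport-Zink tower is the compact induction of that of $\M(b)$ to the similitude group. So one has a non-zero supercuspidal part exactly when the other does.

The $L$-parameter of $\pi$ is a sum of representations $\rho\boxtimes S_j$ of $W_F\times SL_2$, where $S_j$ is irreducible of dimension $j$. Our first result says which representations occur.

\begin{theorem}\label{A}
Let $a\geq2$. A supercuspidal representation $\pi$ occurs in $\M(b)$ for some non-basic $b$ if and only if its parameter has a summand $\rho\boxtimes S_j$ with $(j-1)\dim\rho\geq2$.
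\end{theorem}

The second result concerns a fixed polygon. Define $D$ and $\nu$ by requiring that the part of slope $>1/2$ of the $p$-divisible group attached to $b$ has height $2D$ and dimension $D+\nu$.

\begin{theorem}\label{B}
Let $b$ be non-basic. Assume that
\begin{enumerate}
\item the Newton polygon has exactly three distinct slopes, or
\item $n\geq\lfloor (D+2)^2/4\rfloor+a-\nu$, and $1/2$ is a slope.
\end{enumerate}
Then no supercuspidal representation occurs in $\M(b)$ if and only if $b$ satisfies (HN).
\end{theorem}

For signature $(2,n-2)$ we determine all pairs $(\pi,b)$, with $b$ non-basic, such that $\pi$ occurs in $\M(b)$. The same argument shows that the quadratic term in (2) cannot be removed; see corollary \ref{one} and the discussion after it. We have not determined all such pairs when $a\geq3$.

The method also applies to the symplectic case, and it has a global consequence.

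\begin{theorem}\label{C}
For every $g\geq4$ there is a non-basic Rapoport-Zink tower for $GSp_{2g}$ whose cohomology has a non-zero supercuspidal part.
\end{theorem}

\begin{theorem}\label{D}
Consider a proper PEL Shimura variety whose local datum at $p$ is the unitary similitude datum above, with $a\geq2$ and $n\geq5$. If the level away from $p$ is small enough, then the cohomology of its non-basic locus, at infinite level at $p$, has a non-zero supercuspidal part.
\end{theorem}

In the remaining signatures $(1,n-1)$ and $(2,2)$ all non-basic polygons satisfy (HN). These are therefore the only signatures for which the basic locus computes the supercuspidal cohomology degree by degree. Our statements concern individual cohomology groups, so they do not contradict the Harris-Viehmann conjecture. They use the endoscopic classification (\cite{Ar}, \cite{Mok}, \cite{KMSW}).

The idea of the proof is as follows. Extend $\pi$ by zero to a sheaf on $\Bun_G$. Its geometric constant term along a maximal parabolic subgroup has one component $\CT^\theta$ for each degree $\theta$. It vanishes for $\theta>0$, and $\CT^0$ is the Jacquet module. The $\pi$-part of the cohomology of $\M(b)$ is built from those $\CT^\theta$ for which $-\theta$ is at most the distance between the two polygons at a break point. Under (HN) only the Jacquet module is left, which is Boyer's trick. We determine when the next term $\CT^{-1}$ is non-zero. It can be read off from the Jacquet modules of the basic tower of signature $(1,n-1)$, and the theorem of Hansen-Kaletha-Weinstein \cite{HKW} shows that this tower relates $\pi$ to non-supercuspidal members of its $L$-packet.

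Geometric constant terms in this setting are studied by Hamann-Hansen-Scholze \cite{HHS} and Takaya \cite{Ta}. They conjecture that all constant terms vanish only for supercuspidal parameters. For minuscule $\mu$ one needs more, namely the degree in which a constant term first appears. Bertoloni Meli and Koshikawa \cite{BK} describe the coherent sheaves that should correspond to supercuspidal representations under the categorical Langlands conjecture; we do not use that conjecture. The filtration of proposition \ref{fil} goes back to Braverman-Gaitsgory \cite{BG}. For Eisenstein series and Borel subgroups it was adapted to the Fargues-Fontaine curve by Hamann \cite{Ham}, and the general case is announced in \cite{HHS}. The use of \cite{HKW} to move inside an $L$-packet is taken from Hamann \cite{Ham2} and Peng \cite{Pe}. The use of line bundles in the spectral action follows \cite{FS}, X.2.

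Section 2 reviews constant terms and their relation with Hecke operators. Section 3 describes the polygons and the parameters of unitary groups, and section 4 studies $\CT^{-1}$. Theorems \ref{A}, \ref{B} and \ref{C} are proved in section 5, and theorem \ref{D} in section 6.

\section{Constant terms of sheaves on $\Bun_G$}

In this section $G$ is any quasi-split group over $\Q_p$, with splitting field $E$. We fix $\Ql\simeq\C$. We use the category $D(\Bun_G,\Ql)$ of \cite{FS}, with the six operations as in \cite{HHS}. The stalk $A_b$ of an object $A$ is a complex of smooth representations of $J_b(\Q_p)$. For $b$ basic and $\pi$ a representation of $J_b(\Q_p)$, we write $\pi_!$ for its extension by zero.

We say that $A$ has \emph{finite length} if it is compact and universally locally acyclic. Equivalently, the total cohomology of all its stalks has finite length. In this case $\End(A)$ is finite dimensional, so an endomorphism decomposes $A$ into generalized eigenspaces. We recall three facts from \cite{FS}.

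\medskip
\noindent(F1) (IX.2, IX.3.) Each representation $V$ of $\widehat G$ gives a Hecke operator $T_V$, which preserves finite length and carries an action of $W_E$. Tensor products correspond to compositions. If $V\neq0$ then $T_V$ is conservative, because the trivial representation is a summand of $V^\vee\otimes V$. For a minuscule $\mu$, the corresponding operator $T_\mu$ satisfies
\[(T_\mu\pi_!)_b\simeq R\Gamma_c(\M(b),\Ql)\otimes^{\mathbb L}_{G(\Q_p)}\pi\]
up to shift and twist. This stalk is zero for $b\notin B(G,\mu)$.

\medskip
\noindent(F2) (IX.4, IX.7.) An object of finite length is canonically a sum $\bigoplus_\psi A[\psi]$ over semisimple parameters, compatibly with Hecke operators. Suppose $A$ has parameter $\psi$. Then the parameter of each constituent of $A_b$ induces $\psi$, after an unramified twist by the center of $\widehat{J_b}$. In particular $A$ is supported on the semistable locus if $\psi$ does not factor through a proper Levi subgroup. Parameters are compatible with parabolic induction. For inner forms of $GL_n$ they are the usual semisimplified parameters (\cite{HKW}, theorem 1.0.3).

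\medskip
\noindent(F3) (X.1.) The operator $T_V$ is the action of a vector bundle $\mathcal V$ on the stack of parameters, and $W_E$ acts through the universal cocycle. This has two consequences for objects $A$ of finite length with parameter $\psi$.

First, by the Cayley-Hamilton theorem, the eigenvalues of any $x\in\Ql[W_E]$ on $T_VA$ are among its eigenvalues on $V\circ\psi$.

Second, let $R$ be the completed local ring of the coarse moduli space at $\psi$. Its maximal ideal acts nilpotently on such objects. Hence every direct summand of $\mathcal V_R$ acts on them, compatibly with tensor products. A summand of rank one acts by an equivalence, whose inverse is given by its dual.
\medskip

Let $P=MU$ be a standard maximal parabolic subgroup, with the maps
\[\Bun_G\xleftarrow{\ \mathfrak p\ }\Bun_P\xrightarrow{\ \mathfrak q\ }\Bun_M.\]
Put $\CT=\mathfrak q_!\mathfrak p^*$. Fix a positive rational multiple $\omega$ of the character $\det\mathrm{Lie}\,U$, and define the degree of an $M$-bundle by means of $\omega$. Let $\CT^\theta$ be the part of $\CT$ on the components of degree $\theta$. It preserves finite length, by \cite{HHS}, theorem 1.2.1 (2) and (3). The definition of $\CT$ makes sense for any parabolic subgroup, and it is transitive by base change.

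\begin{lemma}\label{stalk}
\begin{enumerate}
\item Let $b_M\in B(M)$ have image $b\in B(G)$. Suppose that the vector bundle attached to $b_M$ and $\mathrm{Lie}\,U$ has positive slopes. Then $(\CT A)_{b_M}\simeq A_b$, up to a shift and an unramified twist.
\item $A$ is supported on the semistable locus if and only if $\CT^\theta A=0$ for all $P$ and all $\theta>0$. In this case $\CT^0A$ is supported on the semistable locus, and its stalks are the Jacquet modules of those of $A$, up to an unramified twist.
\end{enumerate}
\end{lemma}
\begin{proof}
See also \cite{HHS}, \S2.2. In (1) the fiber of $\mathfrak q$ is the classifying stack of an iterated extension of positive Banach-Colmez spaces, and it maps to the stratum of $b$. Its compactly supported cohomology is a shifted line, on which $J_b(\Q_p)$ acts by a modulus character (\cite{HI}).

A semistable bundle has no reduction of positive degree. An unstable bundle has a reduction as in (1), obtained by coarsening its Harder-Narasimhan reduction. This proves the equivalence in (2). Finally, a reduction of degree $0$ of a semistable bundle has a semistable Levi quotient. Over such a point the fiber of $\mathfrak q$ is the classifying stack of the unipotent radical of a parabolic subgroup of $J_b(\Q_p)$, and $\mathfrak q_!$ takes coinvariants.
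\end{proof}

Write $V|_{\widehat M}=\bigoplus_kV_k$, where the Hecke operator $T_{V_k}$ on $\Bun_M$ raises the degree by $k$.

\begin{proposition}\label{fil}
There is a rational number $c$, depending only on $P$ and $\omega$, such that $\CT^\theta(T_VA)$ has a finite $W_E$-equivariant filtration whose graded pieces are shifts of
\[T_{V_k}(\CT^{\theta-k}A)\otimes\ab^{ck}.\]
\end{proposition}
\begin{proof}
Let $Z$ classify a point $x$ of $\mathrm{Div}^1_E$, a modification of $G$-bundles $\E\dashrightarrow\E'$ at $x$, and a reduction $\E'_P$ of $\E'$. By base change, $\CT(T_VA)$ is the $!$-pushforward along $(\E'_M,x)$ of the tensor product of the Satake sheaf $\mathcal S_V$ with the pullback of $A$ by $\E$.

At a geometric point, $\E'_P$ induces a reduction $\E_P$ of $\E$, since $G/P$ is proper. Let $Z_k$ be the locus where $\deg\E'_M-\deg\E_M=k$. After trivializing $\E'_P$ near $x$, these loci become unions of semi-infinite orbits. By \cite{FS}, VI.3.1, they are locally closed, finitely many of them meet the support of $\mathcal S_V$, and $Z_k$ is the stack of modifications of $P$-bundles raising the degree by $k$. Excision gives a filtration indexed by $k$. It is defined over $\mathrm{Div}^1_E$, hence is $W_E$-equivariant.

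On $Z_k$ the map $(\E'_M,x)$ factors through
\[f:Z_k\longrightarrow\Bun_P\times_{\Bun_M}\mathrm{Hck}_M,\]
which remembers $\E_P$ and $\E_M\dashrightarrow\E'_M$. By Beauville-Laszlo gluing, $f$ is a base change of a part of
\[[L^+P\backslash \mathrm{Gr}_P]\longrightarrow[L^+P\backslash\mathrm{Gr}_M].\]
The Satake equivalence identifies this constant term with restriction to $\widehat M$ (\cite{FS}, VI.7.13 and the proof of IX.7.2). Thus $f_!\mathcal S_V$ is the Satake sheaf of $V_k$, with a shift and a Tate twist proportional to $k$. The sheaf coming from $A$ is pulled back from $\Bun_P$. The projection formula and base change now give the graded piece.
\end{proof}

\begin{corollary}\label{top}
Let $\pi$ be a supercuspidal representation on a basic stratum, and suppose that the $P$-reductions of the corresponding bundle have integral degree. Let $k$ be maximal with $V_k\neq0$. Then $\CT^\theta\pi_!=0$ for $\theta\geq0$, and $\CT^\theta(T_V\pi_!)=0$ for $\theta>k-1$. Up to shift and twist,
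\[\CT^{k-1}(T_V\pi_!)\simeq T_{V_k}(\CT^{-1}\pi_!).\]
In particular, if $k>1$ and $\CT^{-1}\pi_!\neq0$, then $T_V\pi_!$ has a non-zero stalk at some non-basic point.
\end{corollary}
\begin{proof}
Combine lemma \ref{stalk} (2), proposition \ref{fil} and the conservativity of $T_{V_k}$.
\end{proof}

\section{Polygons and parameters}

We return to the unitary group $G$. A $G$-bundle is a hermitian vector bundle of rank $n$ on the Fargues-Fontaine curve of $F$, and $\Bun_G$ has two components, indexed by $\kappa\in\Z/2\Z$. Exchanging the two embeddings of $F$ replaces a representation of $\widehat G=GL_n$ by its dual. We fix the embedding so that $T_\mu=T_{\wedge^a\std}$.

The standard maximal parabolic subgroups are the $P_D$ for $1\leq D\leq n/2$, with Levi subgroup
\[M=\mathrm{Res}_{F|\Q_p}GL_D\times U(m),\qquad m=n-2D.\]
We write $\CT_D^\theta$ for the constant term, where $\theta\in\Z$ is the degree of the rank $D$ bundle. A component of $\Bun_M$ is determined by $\theta$ and by the component of $\Bun_G$ to which it maps.

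We have $\std|_{\widehat M}=W_+\oplus W_0\oplus W_-$, with dimensions $D,m,D$ and degrees $1,0,-1$. A parameter of $M$ is written $\psi=(\tau,\phi')$. Here $W_F$ acts on the three summands by $\tau$, $\phi'$ and the conjugate dual $\tau^*$ of $\tau$. For $V=\wedge^a\std$,
\begin{equation}\label{Vk}
V_k=\bigoplus_{i-j=k}\wedge^iW_+\otimes\wedge^jW_-\otimes\wedge^{a-i-j}W_0.
\end{equation}
The largest $k$ with $V_k\neq0$ is $\min(a,D)$. If $m\geq1$, then $V_k\neq0$ for all $0\leq k\leq\min(a,D)$. Indeed, in a monomial with $k>0$ one can always move a basis vector from $W_+$ to $W_0$, or from $W_0$ to $W_-$.

Let $b\in B(G,\mu)$ be non-basic. Let $\E^+$ be the part of positive slope of the associated bundle, with slopes $\lambda_1>\dots>\lambda_r>0$ of multiplicities $d_1,\dots,d_r$. The slopes $>1/2$ of the $p$-divisible group are the $(1+\lambda_i)/2$. So $\E^+$ has rank $D$ and degree $\nu$, in the notation of the introduction. In this normalization the first half of the Hodge polygon is $x\mapsto\min(x,a)$. Mazur's inequality says that $\lambda_1\leq1$ and $\nu\leq a$, and
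\[\text{(HN) holds}\iff\lambda_1=1\ \text{ or }\ \nu=a.\]
If (HN) fails, then $2\leq\nu+1\leq\min(a,D)$. We denote by $b_M\in B(M)$ the point given by $\E^+$ and the part of slope zero. Lemma \ref{stalk} (1) applies to it.

The following is the known direction of theorem \ref{B}.

\begin{proposition}[cf. \cite{Sh}, \cite{GI}]\label{boyer}
If $b$ satisfies (HN), no supercuspidal representation occurs in $\M(b)$.
\end{proposition}
\begin{proof}
Let $x\leq D$ be a break point on the Hodge polygon. By lemma \ref{stalk} (1), $(T_\mu\pi_!)_b$ is a stalk of $\CT_x^{\min(x,a)}(T_\mu\pi_!)$. This vanishes by corollary \ref{top}.
\end{proof}

We now recall what we need about discrete series. A discrete parameter $\phi$ is an $n$-dimensional sum of distinct irreducible representations $\rho\boxtimes S_j$, each conjugate self-dual of sign $(-1)^{n-1}$. Twisting by the unramified quadratic character $\eta$ of $F^\times$ changes this sign. A character $\ep$ of the centralizer $S_\phi$ attaches a sign $\ep(\rho,j)$ to each summand. It defines a discrete series representation $\pi(\phi,\ep)$ on the basic stratum with $(-1)^\kappa=\prod\ep(\rho,j)$, see \cite{Mok}, \cite{KMSW}. We put $S_0=0$ and $\ep(\rho,0)=1$.

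\medskip
\noindent(L1) (\cite{Moe}, \cite{MT}; see also \cite{Pe}, \S2.) The representation $\pi(\phi,\ep)$ is supercuspidal if and only if, for every summand with $j\geq2$, we have $\rho\boxtimes S_{j-2}\subset\phi$ and $\ep(\rho,j)=-\ep(\rho,j-2)$. Suppose instead that $\rho\boxtimes S_j$ and $\rho\boxtimes S_{j-2}$ both lie in $\phi$ and have the same sign. Then $\pi(\phi,\ep)$ embeds in
\[\mathrm{St}_{j-1}(\rho)\ab^{1/2}\rtimes\pi(\phi',\ep|_{\phi'}),\]
where $\phi'$ is $\phi$ with these two summands removed.

\medskip
\noindent(L2) (\cite{Pe}, theorem A.) The Fargues-Scholze parameter of $\pi(\phi,\ep)$ is the semisimplification $\phi^{ss}$.

\medskip
\noindent(L3) (\cite{HKW}, theorem 1.0.2.) For $V$ irreducible, the basic stalk of $T_V\pi(\phi,\ep)_!$ has class
\[\sum_{\ep'}\dim\Hom_{S_\phi}(\ep\ep',V)\,[\pi(\phi,\ep')]+e,\]
where the character of $e$ vanishes on the regular elliptic set. (The complex in loc. cit. is the smooth dual of our stalk for the contragredient representation. The formula is the same, because the transfer of elliptic characters used there commutes with $g\mapsto g^{-1}$.)
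\medskip

The Euler-Poincar\'e pairing $\mathrm{EP}=\sum(-1)^i\dim\mathrm{Ext}^i$ equals the elliptic pairing of characters (\cite{SS}, III.4). So it is positive semi-definite, the discrete series are orthonormal for it, and $e$ lies in its radical.

\section{The first constant term of a supercuspidal representation}

Let $\pi=\pi(\phi,\ep)$ be supercuspidal. Let $\Delta_D$ be the division algebra $\End(\O(-1/D))$ over $F$.

\begin{proposition}\label{first}
Let $\pi$ lie on either basic stratum.
\begin{enumerate}
\item $\CT_D^{-1}\pi_!$ is supported on the semistable locus. It is thus given by a complex $X_D$ of representations of $\Delta_D^\times\times U'$, where $U'$ is a unitary group in $m$ variables.
\item $T_\std\pi_!$ is supported on the semistable locus. Up to shift and twist, its Jacquet module of type $P_D$ is $T_{W_+}(\CT_D^{-1}\pi_!)$.
\end{enumerate}
\end{proposition}
\begin{proof}
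Suppose that $\CT_D^{-1}\pi_!$ has a non-zero stalk at an unstable $M$-bundle. By lemma \ref{stalk} for $M$, it has a non-zero constant term at a destabilizing reduction. This reduction is of one of two kinds. It may be a subbundle of the rank $D$ bundle, of rank $D'<D$ and slope $>-1/D$, hence of degree $\theta\geq0$. Or it may be an isotropic subbundle of the hermitian part, of rank $D'-D$ and degree $\theta+1\geq1$. In both cases transitivity gives $\CT_{D'}^\theta\pi_!\neq0$ with $\theta\geq0$. This contradicts corollary \ref{top}, and proves (1).

Part (2) follows from corollary \ref{top} with $k=1$ and lemma \ref{stalk} (2).
\end{proof}

For $\rho$ occurring in $\phi$, let $h_\rho$ be the largest $j$ with $\rho\boxtimes S_j\subset\phi$. An irreducible representation of $\Delta_D^\times$ has \emph{type} $(\rho,t)$ if its Jacquet-Langlands transfer is an unramified twist of $\mathrm{St}_t(\rho)$. Then $D=t\dim\rho$.

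\begin{theorem}\label{main}
Let $\pi$ be a supercuspidal representation of $G(\Q_p)$.
\begin{enumerate}
\item The $\Delta_D^\times$-factor of every constituent of $X_D$ has type $(\rho,t)$ for some $\rho$ and some $1\leq t<h_\rho$.
\item Conversely, if $1\leq t<h_\rho$ and $D=t\dim\rho$, then $X_D$ has a constituent of type $(\rho,t)$. If $t=h_\rho-1$, we can choose it so that its $U'$-factor is the supercuspidal representation $\pi'=\pi(\phi',\ep|_{\phi'})$, where
\[\phi'=\phi-\rho\boxtimes S_{h_\rho}-\rho\boxtimes S_{h_\rho-2}.\]
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Let $(\tau,\phi'')$ be the parameter of a constituent. The functor $T_{W_+}$ is conservative and preserves parameters. So by proposition \ref{first} (2), this parameter appears in a Jacquet module of a representation with parameter $\phi^{ss}$. After an unramified twist of $\tau$ we get
\[\tau\oplus\phi''\oplus\tau^*=\phi^{ss}.\]
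Since $\tau$ comes from $\Delta_D^\times$, it is a segment. It therefore has the form $\rho\ab^x\oplus\dots\oplus\rho\ab^{x+t-1}$, with $\rho$ in $\phi$ and all exponents at most $(h_\rho-1)/2$ in absolute value. Thus $t\leq h_\rho$. If $t=h_\rho$, both $\tau$ and $\tau^*$ contain $\rho\ab^{(h_\rho-1)/2}$. This is impossible, as it has multiplicity one in $\phi^{ss}$.

(2) Put $h=h_\rho$. Let $\ep'$ be $\ep$ with the sign at $(\rho,h)$ changed, and let $\sigma=\pi(\phi,\ep')$. By (L1), $\pi'$ is supercuspidal and $\sigma$ embeds in $\mathrm{St}_{h-1}(\rho)\ab^{1/2}\rtimes\pi'$. The character $\ep\ep'$ occurs in $\std$ with multiplicity $h\dim\rho$. So by (L3) the stalk of $T_\std\pi_!$ has non-zero Euler-Poincar\'e pairing with $\sigma$. One of its constituents then has the same cuspidal support as $\sigma$.

The Jacquet module of type $P_D$ of this constituent has a subquotient whose $GL_D$-factor is supported on $t$ unramified twists of $\rho$. For $t=h-1$ the other factor is $\pi'$. Now apply proposition \ref{first} (2). The operator $T_{W_+}$ preserves parameters. It acts on the first factor of $\Bun_M$ only, so it also respects the Bernstein decomposition for $U'$. Hence $X_D$ has the required constituent.
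\end{proof}

To pass from $X_D$ to a given Newton polygon we need a statement for $GL_D$ over $F$. Let $T_k$ be the minuscule Hecke operator raising the degree by $k$.

\begin{lemma}\label{gl}
Let $X\neq0$ be a complex of representations of $\Delta_D^\times$ whose total cohomology has finite length, placed at $\O(-1/D)$. Let $\E^+$ have rank $D$, degree $k-1$ and slopes in $(0,1)$. Suppose that $\E^+$ is semistable, or that $X$ has a one-dimensional constituent. Then the stalk of $T_kX_!$ at $\E^+$ is non-zero.
\end{lemma}
\begin{proof}
Each Bernstein block of $\Delta_D^\times$ is equivalent to the category of $\Ql[z^{\pm1}]$-modules. So the thick subcategory generated by $X$ contains every irreducible constituent of $X$. The complexes for which the stalk vanishes form a thick subcategory. We may therefore assume that $X$ is irreducible.

If $\E^+$ is semistable, \cite{HKW}, theorem 1.0.2 shows that the elliptic character of the stalk is, up to sign, $\binom Dk$ times that of the Jacquet-Langlands transfer of $X$. It is thus non-zero.

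Suppose that $X$ is a character. Up to a shift the stalk is $R\Gamma_c(\Omega,\mathcal L)$. Here $\Omega$ is the open subspace of a Grassmannian which parametrizes the minuscule modifications of $\E^+$ isomorphic to $\O(-1/D)$, and $\mathcal L$ is the local system given by $X$. It is pulled back from $\Bun_{\mathbb G_m}$ by the determinant. The determinant of the modification is constant on the Grassmannian, so $\mathcal L$ is constant.

By \cite{CFS}, \S5, the space $\Omega$ is non-empty if the polygon with slopes $\lambda_i+1/D$ is dominated by $(1^k,0^{D-k})$, where the $\lambda_i$ are the slopes of $\E^+$. This holds, because $0<\lambda_i\leq1-1/D$ and the total degree is $k$. The top compactly supported cohomology of $\Omega$ is then non-zero.
\end{proof}

\section{Application to non-basic Rapoport-Zink spaces}

\begin{proof}[Proof of theorem \ref{A}]
Suppose that $D=(h_\rho-1)\dim\rho\geq2$ for some $\rho$. Then $\CT_D^{-1}\pi_!\neq0$ by theorem \ref{main}, and $\min(a,D)\geq2$. By corollary \ref{top}, $T_\mu\pi_!$ has a non-zero stalk at a non-basic point.

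Suppose on the contrary that every summand with $j\geq2$ is $\chi\boxtimes S_2$ with $\chi$ a character. Then $\phi^{ss}$ is multiplicity free. Its constituents are the $\chi\ab^{\pm1/2}$ and some conjugate self-dual representations. Assume that $\pi$ occurs in $\M(b)$ with $b$ non-basic.

The first slope $\lambda_1$ contributes an inner form of $GL_{d_1}$ to $J_b$. By (F2) and (L2), this inner form has an irreducible representation with parameter $\tau$ such that $\tau\oplus\tau^*\subset\phi^{ss}$. By multiplicity one, $\tau$ is a sum of characters $\chi\ab^{\pm1/2}$ with distinct $\chi$. No two of these differ by $\ab$, so such a parameter comes only from the split form. Hence $\lambda_1$ is an integer, so $\lambda_1=1$ and (HN) holds. This contradicts proposition \ref{boyer}.
\end{proof}

\begin{corollary}\label{one}
Suppose that $b$ does not satisfy (HN), and that $\nu=a-1$. If $\pi$ occurs in $\M(b)$, then there is a $\rho$ in its parameter such that
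\[\dim\rho\ \text{ divides every }d_i,\qquad D<h_\rho\dim\rho.\]
The converse holds if $\E^+$ is semistable or if $\dim\rho=1$.
\end{corollary}
\begin{proof}
Here $a\leq D$, and $V_a=\wedge^aW_+$ in \eqref{Vk}. By lemma \ref{stalk} and corollary \ref{top}, $(T_\mu\pi_!)_b$ is the stalk of $T_a(X_D)_!$ at $\E^+$. Necessity follows from theorem \ref{main} (1), together with (F2) for $GL_D$. For sufficiency, use theorem \ref{main} (2), and apply lemma \ref{gl} to the invariants of $X_D$ under a small compact open subgroup of $U'$.
\end{proof}

For $a=2$, the non-basic polygons which fail (HN) are those with $\E^+=\O(1/D)$ and $2\leq D<n/2$. So in this signature the answer is complete: $\pi$ occurs for this polygon if and only if $D=t\dim\rho$ for some $\rho$ and some $1\leq t<h_\rho$.

In general, if $\nu=a-1$ and the $d_i$ have no common factor, then the corollary and (L1) force
\[n\geq(D+1)+(D-1)+\dots=\lfloor(D+2)^2/4\rfloor.\]
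For these polygons the bound in theorem \ref{B} (2) is thus optimal to within one. For example, take $n=11$, $a=3$ and $\E^+=\O(1/2)\oplus\O(1/3)$. Then (HN) fails, but no supercuspidal representation occurs.

\begin{proof}[Proof of theorem \ref{B}]
By proposition \ref{boyer} we may assume that (HN) fails. In both cases $m\geq1$. We must find $\pi$ such that $\CT_D^\nu(T_\mu\pi_!)$ has a non-zero stalk at $b_M$. Several pieces of the filtration of proposition \ref{fil} may now be non-zero, and we separate them by the action of $W_F$.

\smallskip
\emph{Case (1).} Here $\E^+$ is semistable and $D\geq2$. There is an irreducible conjugate self-dual $\rho$ of dimension $D$, for instance the parameter of a suitable simple supercuspidal representation (\cite{Mi}, \S4.1). Twisting by $\eta$, we arrange that its sign is $(-1)^n$. Let
\begin{equation}\label{phi1}
\phi=\rho\boxtimes S_2\oplus\phi',\qquad\phi'=\xi_1\oplus\dots\oplus\xi_m,
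\end{equation}
where the $\xi_i$ are distinct characters of sign $(-1)^{n-1}$. Choose $\ep$ with $\ep(\rho,2)=-1$ and with product $1$. Then $\pi=\pi(\phi,\ep)$ is a supercuspidal representation of $G(\Q_p)$.

By theorem \ref{main}, we have $Y=(\CT_D^{-1}\pi_!)[\psi]\neq0$ for some $\psi=(\tau,\phi')$ with $\tau$ an unramified twist of $\rho$. Put $\tau_1=\tau\ab^c$, with $c$ as in proposition \ref{fil}. We claim that $\tau_1=\rho\ab^{\pm1/2}$. If not, $\tau_1$ is not a constituent of $\phi^{ss}$, and some $x\in\Ql[W_F]$ acts as $0$ on $\phi^{ss}$ and as $1$ on $\tau_1$. Up to a shift,
\[\CT_D^0(T_\std\pi_!)[\psi]\simeq T_{W_+}Y\otimes\ab^c\neq0.\]
By (F3), $x$ is nilpotent on the left side and unipotent on the right side. This proves the claim.

Let $\gamma\in W_F$ be a Frobenius element. By (F3), its eigenvalues on the $k$-th graded piece of $\CT_D^\nu(T_\mu\pi_!)[\psi]$ have absolute value $|\gamma|^{\pm k/2}$, with the sign given by the claim. So the filtration splits. The piece with $k=\nu+1$ is $T_{V_{\nu+1}}Y$, which is non-zero since $V_{\nu+1}\neq0$. The parameter $\psi$ does not factor through a proper Levi subgroup of $M$. By (F2) this piece is supported at the semistable point of its component, which is $b_M$.

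\smallskip
\emph{Case (2).} Put $s=n-\lfloor(D+2)^2/4\rfloor$ and $l=a-\nu-1$, so that $0\leq l<s$. The group $F^\times/\Q_p^\times$ has a quotient $\Z_p$. We can therefore choose characters $\xi_1,\dots,\xi_s$ of sign $(-1)^{n-1}$, and an element $\gamma$ of inertia, such that $\xi_i(\gamma)$ has order $p^i$. The products of the $\xi_i(\gamma)$ over distinct subsets are then distinct. Put $\zeta=\xi_1(\gamma)\cdots\xi_l(\gamma)$. Let
\[\phi=\chi\boxtimes(S_{D+1}\oplus S_{D-1}\oplus\cdots)\oplus\xi_1\oplus\dots\oplus\xi_s,\]
where $\chi\in\{1,\eta\}$ gives the correct sign. Choose $\ep$ alternating as in (L1), and adjust $\ep(\xi_1,1)$ so that the product is $1$. Let $\pi=\pi(\phi,\ep)$.

By theorem \ref{main} there is a parameter $\psi=(\tau,\phi'^{ss})$, with $\tau$ unramified, such that $(\CT_D^{-1}\pi_!)[\psi]$ has a direct summand $X_!\boxtimes\pi'_!$. Here $\pi'$ is supercuspidal, and $X\neq0$ has one-dimensional constituents.

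Consider the part of the filtration of $\CT_D^\nu(T_\mu\pi_!)[\psi]$ given by the summand $(i,j)$ of \eqref{Vk}. It is non-zero only if $i-j\geq\nu+1$. By (F3), $\zeta$ is an eigenvalue of $\gamma$ on it only if $a-i-j\geq l$, that is, $i+j\leq\nu+1$. So only $(i,j)=(\nu+1,0)$ contributes to the generalized $\zeta$-eigenspace. This eigenspace therefore has a direct summand
\[T_{\nu+1}X_!\boxtimes B,\]
where $B$ is the generalized $\zeta$-eigenspace in $T_{\wedge^lW_0}\pi'_!$. The first factor has a non-zero stalk at $\E^+$, by lemma \ref{gl}. It remains to show that $B$ is non-zero and is supported on the semistable locus.

The eigenvalue $\zeta$ has multiplicity one in $\wedge^l\phi'^{ss}$. So $B$ is obtained from $\pi'_!$ by a line bundle as in (F3), and $B\neq0$. Suppose that $B$ has a non-zero stalk at an unstable point. By lemma \ref{stalk} and (F2), we get $(\CT^\theta B)[\psi']\neq0$ for some maximal parabolic subgroup of $U(m)$, some $\theta>0$, and some $\psi'=(\tau',\phi'')$ such that $\tau'\oplus\phi''\oplus\tau'^*$ agrees with $\phi'^{ss}$ on inertia. Each $\xi_i$ is conjugate self-dual and occurs once on inertia, so $\tau'$ is unramified. As above, $\zeta$ can then occur only in the summand $(i,j)=(0,0)$ of the filtration of $\CT^\theta(T_{\wedge^lW_0}\pi'_!)[\psi']$. That summand is built from $\CT^\theta\pi'_!=0$, a contradiction.
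\end{proof}

\begin{proof}[Proof of theorem \ref{C}]
We first work with $Sp_{2g}$. The statements (L1) and (L3) hold for this group, by \cite{Ar}, \cite{Xu} and \cite{HKW}; we will not need (L2). Take $\phi=\rho\boxtimes S_2\oplus\phi'$, where $\rho$ is irreducible symplectic of dimension $4$. For $\phi'$ take the sum of $g-4$ distinct irreducible orthogonal representations of $W_{\Q_p}$ of dimension $2$ and of the character that makes the determinant trivial. Let $\pi_0$ be a member of the packet with $\ep(\rho,2)=-1$. It is supercuspidal.

Let $P$ have Levi subgroup $GL_4\times Sp_{2g-8}$, and use the degree of the rank $4$ bundle. The standard representation of $SO_{2g+1}$ has degrees $k\in\{0,\pm1\}$ for every maximal parabolic subgroup. So $T_\std\pi_{0!}$ is supported on the semistable locus. Changing the sign $\ep(\rho,2)$ gives a discrete series representation with cuspidal support on the Levi subgroup of $P$. As in the proof of theorem \ref{main} (2), it follows that $T_\std\pi_{0!}$ has a non-zero Jacquet module along $P$. By corollary \ref{top}, $\CT^{-1}\pi_{0!}\neq0$.

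Let $\pi$ be a supercuspidal representation of $GSp_{2g}(\Q_p)$ whose restriction contains $\pi_0$. For the corresponding parabolic subgroup use $\omega=\det\cdot\,\mathrm{sim}^{-2}$. The two parabolic subgroups have the same unipotent radical. So by base change the constant term commutes with pullback to the symplectic group, and $\CT^{-1}\pi_!\neq0$. The conjugates of $\mu$ pair with $\omega$ to $j-2$, where $0\leq j\leq4$. The largest $k$ is therefore $2$, and corollary \ref{top} applies.
\end{proof}

\section{Application to unitary Shimura varieties}

Assume that $a\geq2$ and $n\geq5$. Let $j$ be the inclusion in $\Bun_G$ of the basic stratum of $B(G,\mu)$, and let $J$ be its automorphism group. When all non-basic polygons satisfy (HN), the supercuspidal parts of the cohomology of the basic period domain with and without supports agree. This was conjectured in \cite{CFS} and is proved in \cite{Wu}, theorem 1.5. We first show that the analogous statement fails here.

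\begin{proposition}\label{clean}
There are supercuspidal representations $\pi$ of $G(\Q_p)$ and $\pi_J$ of $J$ such that
\[R\Hom(T_\mu\pi_!,j_!\pi_J)\longrightarrow R\Hom(T_\mu\pi_!,j_*\pi_J)\]
is not an isomorphism.
\end{proposition}
\begin{proof}
Take $\phi$ and $\pi$ as in \eqref{phi1}, with $\dim\rho=2$ and $m=n-4$. Let $\mathcal V_R$ be the bundle attached to $\std$ at $\phi^{ss}$, as in (F3). The image of $R[W_F]$ in its endomorphisms is a finite $R$-algebra. The semisimple quotient of this algebra is the product of the matrix algebras of the constituents of $\phi^{ss}$, and these have multiplicity one. Lifting matrix units gives a decomposition into line bundles
\[\mathcal V_R\simeq L^{\oplus2}\oplus L'^{\oplus2}\oplus L_1\oplus\dots\oplus L_m.\]
The summands correspond to $\rho\ab^{1/2}$, $\rho\ab^{-1/2}$ and the $\xi_i$. We may choose the decomposition to refine the one by absolute values of the eigenvalues of a Frobenius element $\gamma$. The conjugate duality $\mathcal V\simeq\mathcal V^\vee$ exchanges the first two constituents, so $L'\simeq L^{-1}$.

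Thus $T_\std\pi_!$ is a sum of $n$ objects, each obtained from $\pi_!$ by an equivalence. Each has derived endomorphisms $\Ql$, and each is supported on the semistable locus by proposition \ref{first}. So each is indecomposable, and its class has Euler-Poincar\'e norm $1$. By (L3) the sum of these classes is
\[4[\sigma]+[\pi_1]+\dots+[\pi_m]\]
modulo the radical. Here $\sigma$ is obtained by changing the sign at $\rho\boxtimes S_2$, and $\pi_i$ by changing the sign at $\xi_i$. The $\pi_i$ are supercuspidal and $\sigma$ is not.

A class of norm $1$ pairs non-trivially with at most one of these representations, and then to $\pm1$. The pairings add up to $n$. Hence each class is equal to one of $[\sigma],[\pi_1],\dots,[\pi_m]$ modulo the radical. The objects $L\pi_!$ and $L^{-1}\pi_!$ each occur twice, so both have class $[\sigma]$. The $L_i\pi_!$ have the remaining classes. Being indecomposable, they are shifts of irreducible supercuspidal representations.

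This argument applies to every supercuspidal member of the packet, on either basic stratum. Since $a-2\leq m$, we can put $N=L_1\cdots L_{a-2}$. By iteration, $N\pi_!$ is a shift of $j_!\pi_J$ for an irreducible supercuspidal $\pi_J$. The object $B=L^2N\pi_!$ is an indecomposable direct summand of $T_\mu\pi_!$. It has two further properties.

First, $R\Hom(N\pi_!,B)=R\Hom(L^{-1}\pi_!,L\pi_!)$ has Euler characteristic $\mathrm{EP}(\sigma,\sigma)=1$. Since $\pi_J$ is projective and injective, some shift $\pi_J[s]$ is a direct summand of $j^*B$.

Second, $B$ is not a shift of $j_!\pi_J$. Otherwise $L\pi_!$ would be a shift of $L^{-1}\pi_!$. Both have class $[\sigma]$, so both have non-zero Jacquet modules along $P_2$. By proposition \ref{first} these are summands of
\[\bigoplus_\psi T_{W_+}(\CT_2^{-1}\pi_!)[\psi]\otimes\ab^c.\]
By theorem \ref{main} (1) and (F3), the eigenvalues of $\gamma$ on each $\psi$-summand have a single absolute value. They have different absolute values on $L^{\oplus2}\pi_!$ and on $L'^{\oplus2}\pi_!$. So the two Jacquet modules have no parameter in common, a contradiction.

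The first property gives maps $u:j_!\pi_J[s]\to B$ and $v:B\to j_*\pi_J[s]$ with $j^*(vu)=\mathrm{id}$. If $v$ lifted to $j_!\pi_J[s]$, then $u$ would be split. As $B$ is indecomposable, this would contradict the second property.
\end{proof}

Now take a Shimura variety as in theorem \ref{D}, and fix the level $K^p$ away from $p$. For a level $K$ at $p$, let $S_K$ be the associated Berkovich space over $\C_p$. Let $S_K^{bas}$ be the open subspace of points with basic reduction, and $S_K^{nb}$ its complement. We drop $K$ to denote the colimit of the cohomology over $K$. Thus $R\Gamma(S^{nb})$ is the cohomology of the nearby cycles over the union of the non-basic Newton strata. Theorem \ref{D} asserts that its supercuspidal part is non-zero for $K^p$ small.

\begin{proof}[Proof of theorem \ref{D}]
The supercuspidal part is the same for the similitude group and for $G(\Q_p)$, so we restrict to the latter. Suppose that it vanishes. Then $R\Gamma_c(S^{bas})\to R\Gamma(S)$ is an isomorphism on supercuspidal parts. By Poincar\'e duality the same holds for $R\Gamma(S)\to R\Gamma(S^{bas})$, and hence for the composite
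\begin{equation}\label{glob}
R\Gamma_c(S^{bas})\longrightarrow R\Gamma(S^{bas}).
\end{equation}

By \cite{RZ}, theorem 6.30, $S^{bas}_K$ is a finite union of quotients of the basic Rapoport-Zink space by discrete cocompact subgroups $\Gamma_i$ of the similitude group $J^+\supset J$. Put $\mathcal A=\bigoplus_iC^\infty(\Gamma_i\backslash J^+)$. At infinite level, the Rapoport-Zink space is a $J^+$-torsor over the basic stratum of the Hodge-Tate flag variety $\mathcal F$. This torsor is induced from the $J$-torsor for the group $G$. Let $h:[\mathcal F/G(\Q_p)]\to\Bun_G$ be the Beauville-Laszlo map, which is cohomologically smooth. The spaces $\Gamma_i\backslash J^+$ are compact, so proper and smooth base change identify \eqref{glob} with
\[R\Gamma(\mathcal F,h^*j_!\mathcal A)\longrightarrow R\Gamma(\mathcal F,h^*j_*\mathcal A).\]
Up to a shift, $R\Gamma(\mathcal F,h^*-)$ is the stalk at the trivial bundle of the Hecke operator adjoint to $T_\mu$. Applying $R\Hom_{G(\Q_p)}(\pi,-)$, we find that
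\[R\Hom(T_\mu\pi_!,j_!\mathcal A)\longrightarrow R\Hom(T_\mu\pi_!,j_*\mathcal A)\]
is an isomorphism for every supercuspidal $\pi$. This contradicts proposition \ref{clean}, provided that $\pi_J$ is a direct summand of $\mathcal A|_J$.

To check this, note that one of the $\Gamma_i$ is $I(\Q)\cap K^p$, where $I$ is the group of self-quasi-isogenies of a basic point. The group $I(\mathbb R)$ is compact modulo the center, so $\Gamma=\Gamma_i\cap J$ is discrete and cocompact in $J$. Hence $C^\infty(\Gamma\backslash J)$ is a quotient of $\mathcal A|_J$. Let $f$ be a matrix coefficient of $\pi_J$ with $f(1)\neq0$. For $K^p$ small, $\Gamma$ meets the compact support of $f$ only in $1$. Summation over $\Gamma$ then embeds $\pi_J$ in $C^\infty(\Gamma\backslash J)$. As $\pi_J$ is projective and injective, it is a direct summand of $\mathcal A|_J$.
\end{proof}

\begin{thebibliography}{KMSW}
\bibitem[Ar]{Ar} J. Arthur, \emph{The endoscopic classification of representations: orthogonal and symplectic groups}, AMS Colloq. Publ. 61, 2013.
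\bibitem[BK]{BK} A. Bertoloni Meli, T. Koshikawa, \emph{Cuspidal sheaves on the stack of $L$-parameters}, arXiv:2611.00220.
\bibitem[Bo]{Bo} P. Boyer, \emph{Mauvaise r\'eduction des vari\'et\'es de Drinfeld et correspondance de Langlands locale}, Invent. Math. 138 (1999).
\bibitem[BG]{BG} A. Braverman, D. Gaitsgory, \emph{Geometric Eisenstein series}, Invent. Math. 150 (2002).
\bibitem[CFS]{CFS} M. Chen, L. Fargues, X. Shen, \emph{On the structure of some $p$-adic period domains}, Camb. J. Math. 9 (2021).
\bibitem[FS]{FS} L. Fargues, P. Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.
\bibitem[GI]{GI} I. Gaisin, N. Imai, \emph{Non-semi-stable loci in Hecke stacks and Fargues' conjecture}, arXiv:1608.07446.
\bibitem[Ham1]{Ham} L. Hamann, \emph{Geometric Eisenstein series, intertwining operators, and Shin's averaging formula}, arXiv:2209.08175.
\bibitem[Ham2]{Ham2} L. Hamann, \emph{Compatibility of the Fargues-Scholze and Gan-Takeda local Langlands}, arXiv:2109.01210.
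\bibitem[HHS]{HHS} L. Hamann, D. Hansen, P. Scholze, \emph{Geometric Eisenstein series I: finiteness theorems}, arXiv:2409.07363.
\bibitem[HI]{HI} L. Hamann, N. Imai, \emph{Dualizing complexes on the moduli of parabolic bundles}, arXiv:2401.06342.
\bibitem[Han]{Han} D. Hansen, \emph{Moduli of local shtukas and Harris's conjecture}, Tunisian J. Math. 3 (2021).
\bibitem[HKW]{HKW} D. Hansen, T. Kaletha, J. Weinstein, \emph{On the Kottwitz conjecture for local shtuka spaces}, Forum Math. Pi 10 (2022).
\bibitem[Har]{Har} M. Harris, \emph{Local Langlands correspondences and vanishing cycles on Shimura varieties}, European Congress of Mathematics (Barcelona, 2000), Progr. Math. 201.
\bibitem[HT]{HT} M. Harris, R. Taylor, \emph{The geometry and cohomology of some simple Shimura varieties}, Ann. of Math. Studies 151, 2001.
\bibitem[KMSW]{KMSW} T. Kaletha, A. M\'inguez, S. W. Shin, P.-J. White, \emph{Endoscopic classification of representations: inner forms of unitary groups}, arXiv:1409.3731.
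\bibitem[Ma]{Ma} E. Mantovan, \emph{On non-basic Rapoport-Zink spaces}, Ann. Sci. \'Ec. Norm. Sup\'er. 41 (2008).
\bibitem[Mi]{Mi} Y. Mieda, \emph{Parity of the Langlands parameters of conjugate self-dual representations of $GL(n)$ and the local Jacquet-Langlands correspondence}, arXiv:1603.04691.
\bibitem[Moe]{Moe} C. M{\oe}glin, \emph{Classification et changement de base pour les s\'eries discr\`etes des groupes unitaires $p$-adiques}, Pacific J. Math. 233 (2007).
\bibitem[MT]{MT} C. M{\oe}glin, M. Tadi\'c, \emph{Construction of discrete series for classical $p$-adic groups}, J. Amer. Math. Soc. 15 (2002).
\bibitem[Mok]{Mok} C. P. Mok, \emph{Endoscopic classification of representations of quasi-split unitary groups}, Mem. Amer. Math. Soc. 235 (2015).
\bibitem[Pe]{Pe} H. Peng, \emph{Fargues-Scholze correspondence and endoscopic classification for special orthogonal and unitary groups}, arXiv:2503.04623.
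\bibitem[RV]{RV} M. Rapoport, E. Viehmann, \emph{Towards a theory of local Shimura varieties}, M\"unster J. Math. 7 (2014).
\bibitem[RZ]{RZ} M. Rapoport, T. Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Studies 141, 1996.
\bibitem[SS]{SS} P. Schneider, U. Stuhler, \emph{Representation theory and sheaves on the Bruhat-Tits building}, Publ. Math. IH\'ES 85 (1997).
\bibitem[Sh]{Sh} X. Shen, \emph{On the Hodge-Newton filtration for $p$-divisible groups with additional structures}, Int. Math. Res. Not. (2014).
\bibitem[Ta]{Ta} Y. Takaya, \emph{Second adjointness and cuspidal supports at the categorical level}, arXiv:2408.04582.
\bibitem[Wu]{Wu} J. Wu, \emph{On some non-basic moduli spaces of $p$-adic shtukas}, arXiv:2612.31087.
\bibitem[Xu]{Xu} B. Xu, \emph{On the cuspidal support of discrete series for $p$-adic quasisplit $Sp(N)$ and $SO(N)$}, Manuscripta Math. 154 (2017).
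\end{thebibliography}

\end{document}
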